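\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\parskip=\medskipamount
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Kinf}{K^{\rm inf}}
\DeclareMathOperator{\UNil}{UNil}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\begin{document}

\title{Surgery obstruction groups, UNil and the cyclotomic trace}
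\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a ring with involution which is finite over a finitely generated
commutative ring, for example the integral group ring of a finitely generated
virtually abelian group. We prove that the quadratic $L$-theory of $A$ is, after
2-completion, the Tate construction on the fibre of the cyclotomic trace
$K(A)\to TC(A)$. This answers a question of Rognes and Weiss for these rings.
It gives an exact sequence expressing Cappell's groups $\UNil_*(A;A,A)$ in terms
of Bass Nil $K$-theory and topological cyclic homology, with no regularity
hypothesis on $A$.
\end{abstract}

\section*{Introduction}

Cappell's unitary nilpotent groups \cite{Ca} contain the obstructions to splitting
a homotopy equivalence of manifolds along a codimension 1 submanifold. For a ring
with involution $A$ put $\UNil_n(A)=\UNil_n(A;A,A)$. Connolly and Ranicki
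\cite{CR} proved that
\begin{equation}\label{cr}
\UNil_n(A)~\cong~\ker(L^h_n(A[x])\to L^h_n(A))\qquad(\bar x=x).
\end{equation}
For a Dedekind ring they went on to express this kernel through the twisted
$Q$-groups of Weiss \cite{We}. This led to the calculation of $\UNil_*(\Z)$,
completed by Connolly and Davis \cite{CD} and by Banagl and Ranicki \cite{BR}, and
to Khan's calculation for the group of order two \cite{Kh}. The reduction to
$Q$-groups uses regularity. For a singular ring, such as the group ring of a finite
group, the Bass groups $NK_*(A)$ need not vanish, and a general formula has to take
$K$-theory into account.

Duality defines an action of the group $C_2$ of order two on the connective
$K$-theory spectrum $K(A)$. Weiss and Williams \cite{WW} constructed a map
$$\Xi~:~L^p(A)\to K(A)^{tC_2}$$
from the projective quadratic $L$-spectrum to the Tate construction. Thomason's
homotopy limit problem for hermitian $K$-theory amounts to asking whether $\Xi$ is
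a 2-adic equivalence. For commutative rings containing $1/2$, with trivial
involution and under finiteness conditions, this was proved by Hu, Kriz and Ormsby
\cite{HKO} and by Berrick, Karoubi, Schlichting and {\O}stv{\ae}r \cite{BKSO}. A
version for symmetric forms over rings of integers is in \cite{CDH3}.

For the quadratic $L$-groups of surgery theory the answer is negative:
$K(\Z[x])=K(\Z)$, whereas $\UNil_*(\Z)$ is infinitely generated. Rognes and Weiss
asked whether, under suitable conditions, the error is measured exactly by
topological cyclic homology. That is, they asked whether quadratic $L$-theory is
2-adically the Tate construction on
$$\Kinf(A)~=~\text{fibre}\,(K(A)\to TC(A)).$$
The question is recorded in the introduction of \cite{DMP}. Our first goal is to
answer it for rings which are finite over their centres.

Call a commutative ring $S$ \emph{admissible} if it is noetherian of finite Krull
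dimension, and there is a common bound for the virtual cohomological 2-dimensions
of its residue fields of characteristic $\neq2$ and for the degrees $[k:k^2]$ of
its residue fields of characteristic 2. The ring $\Z$ is admissible, and
admissibility passes to finitely generated algebras, localizations and
henselizations. A \emph{finite $S$-algebra} will mean an associative $S$-algebra,
finitely generated as an $S$-module, with an $S$-linear involution.

\noindent{\bf Theorem A.} {\it Let $A$ be a finite algebra over an admissible
ring. Then $\Xi$ has a natural lift
$$\theta~:~L^p(A)\to \Kinf(A)^{tC_2},$$
and $\theta$ is an equivalence after 2-completion. Thus there is a natural fibre
sequence
$$L^p(A)^\wedge_2\to K(A)^{tC_2}\to TC(A)^{tC_2}.$$}

Theorem A applies to $\Z[G]$ for every finitely generated virtually abelian group
$G$ and every orientation character $w$. Indeed, if $Z\subseteq\ker w$ is a free
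abelian normal subgroup of finite index, then $\Z[G]$ is finite over the finitely
generated ring of elements of $\Z[Z]$ fixed by $G$ and by the involution. So the
theorem covers the surgery obstruction groups of all finite, virtually cyclic and
crystallographic groups. If $1/2\in A$ the last term vanishes, and Theorem A
extends the homotopy limit theorem of \cite{BKSO} to noncommutative rings.

Write $NK(A)$ and $NTC(A)$ for the fibres of $K(A[x])\to K(A)$ and
$TC(A[x])\to TC(A)$.

\noindent{\bf Theorem B.} {\it For $A$ as in Theorem A there is a natural exact
sequence
$$\dots\to\UNil_n(A)\to\pi_n(\tau_{\geq1}NK(A))^{tC_2}\to\pi_nNTC(A)^{tC_2}
\to\UNil_{n-1}(A)\to\dots.$$
If $A$ is regular then $\UNil_n(A)\cong\pi_{n+1}NTC(A)^{tC_2}$.}

The groups here are Cappell's original groups, with decoration $h$. We do not
settle the question of Rognes and Weiss for rings which are not finite over their
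centres, such as group rings of free groups of rank at least two. Harpaz, Nikolaus
and Shah have announced a related comparison, between normal $L$-theory and the
geometric fixed points of real $TC$ (see \cite{DMP,CDH4}). It is not used here.

The paper is organized as follows.

In \S1 we construct $\theta$. At the prime 2, quadratic $L$-theory is \'etale
locally zero, while $TC^{tC_2}$ is an \'etale sheaf. So every natural map from the
first to the second has a unique null-homotopy.

In \S2 we prove Theorem A for commutative rings. The rigidity theorem of Clausen,
Mathew and Morrow reduces it to \cite{BKSO} and to fields of characteristic 2. For
these we compare Kato's filtration of the Witt group with the Tate spectral
sequence.

In \S3 we pass to noncommutative rings, by descent along the square of a
Severi--Brauer variety with the involution interchanging its factors.

In \S4 we prove Theorem B, and use it to calculate $\UNil_*$ for smooth algebras
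in characteristic 2.

\section{The Tate construction and the map $\theta$}

\subsection{Categories with duality}

By a \emph{category} we mean a small idempotent complete stable
$\infty$-category. A category with duality $(\cC,D)$ is always given the quadratic
Poincar\'e structure $P\mapsto\hom(P,DP)_{hC_2}$, and $L(\cC)$ is its $L$-spectrum
\cite{CDH2}. For a ring with involution $A$ and $\epsilon=\pm1$, the category
$\Perf(A)$ with the $\epsilon$-duality has $L$-groups $L^p_*(A,\epsilon)$. We write
$L(A)$, $K(A)$, and so on for the values on $\Perf(A)$, with $\epsilon=1$ unless
stated otherwise.

A \emph{Karoubi sequence} is the inclusion of a thick subcategory followed by the
idempotent completion of the quotient; here the subcategory is required to be
invariant under $D$. A category with a semiorthogonal decomposition into two
subcategories interchanged by $D$ is called \emph{metabolic}.

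Throughout, $K$ is connective and $TC$ is completed at 2. Reversal of the cyclic
bar construction identifies $TC(\cC^{op})$ with $TC(\cC)$, so a duality gives an
action of $C_2$ on $TC(\cC)$ as well as on $K(\cC)$. The trace is equivariant, by
its uniqueness \cite{BGT}.

Write $M^t=M^{tC_2}$, and $M/2$ for the cofibre of multiplication by 2. Then
$M^t/2=(M/2)^t$, and $M^t$ is 2-complete if $M$ is bounded below \cite{NS}. The
Tate construction commutes with filtered colimits of spectra which are uniformly
bounded above, since homotopy orbits and homotopy fixed points both do. Put
$$\Phi(\cC)~=~\text{cofibre}\,(\Xi:L(\cC)\to K(\cC)^t),\qquad
T(\cC)~=~(TC(\cC)^t)^\wedge_2.$$
We shall use the following known results.

\begin{prop}\label{known}\
\begin{itemize}
\item[\rm(i)] {\rm(\cite{CDH2,CDH4})} The map $\Xi$ is natural, and is linear over
the corresponding multiplicative map $L^s\to K^t$ from symmetric $L$-theory. The
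fibre of $L\to K^t\to\Sigma K_{hC_2}$ is the Grothendieck--Witt spectrum $GW$. The
functors $\Phi$ and $T$ take Karoubi sequences to fibre sequences and vanish on
metabolic categories.
\item[\rm(ii)] {\rm(\cite{Wa,CDH3,DGM})} Let $A$ be a connective ring spectrum with
involution and $I\subseteq\pi_0A$ a nilpotent invariant ideal. Then $A\to\pi_0A/I$
induces equivalences on $L$ and on $\Kinf/2$.
\item[\rm(iii)] {\rm(\cite{CM})} If $\cC$ is linear over a quasicompact
quasiseparated scheme $X$, then $U\mapsto TC(\cC_U)$ is an \'etale hypersheaf on
$X$. It vanishes where 2 is invertible.
\item[\rm(iv)] {\rm(\cite{CMM})} On commutative rings $TC/2$ commutes with filtered
colimits. The functor $\Kinf/2$ takes $R\to R/I$ to an equivalence for each
henselian pair $(R,I)$, and vanishes on strictly henselian local rings of residue
characteristic 2.
\item[\rm(v)] {\rm(\cite{BKSO})} If $S$ is admissible, with trivial involution, and
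$1/2\in S$, then $\Phi(S)/2=0$ for both signs $\epsilon$.
\end{itemize}
\end{prop}

In (i), $\Phi$ respects Karoubi sequences because, by \cite{CDH4}, it is also the
cofibre of the map from $L^{\langle-\infty\rangle}$ to the Tate construction on
nonconnective $K$-theory.

\subsection{Lifting quadratic forms}

The next lemma is a henselian version of a theorem of Wall \cite{Wa}; see also
Land \cite{La}.

\begin{lem}\label{hensel}
If $(S,I)$ is a henselian pair and $A$ is a finite $S$-algebra, then
$L(A)\to L(A/IA)$ is an equivalence, for both signs $\epsilon$.
\end{lem}

\begin{proof}
Idempotents lift and $IA$ lies in the radical. So f.g.\ projective modules lift
uniquely up to isomorphism, and nonsingular quadratic forms lift.

Let $\mu$ and $\mu+\delta$ represent two lifts of a form, with
$\delta\in I\Hom(P,P^*)$. Write $*$ for $\epsilon$-transposition, and put
$\lambda=\mu+\mu^*$ and $c=\lambda^{-1}\mu\lambda^{-1}$. For $y\in I\Hom(P,P^*)$ the
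automorphism $1+\lambda^{-1}y$ pulls $\mu$ back to $\mu+y+y^*cy$, modulo elements
$\chi-\chi^*$. The equation
$$y+y^*cy~=~\delta$$
has a solution. Indeed, lift it along a surjection $S^N\to\Hom(P,P^*)$ to a system
$y+\beta(y,y)=\delta$, with $\beta$ bilinear and $\delta\in IS^N$. Modulo $I$ this
has the solution 0, with Jacobian 1, so Hensel's lemma applies.

Thus forms lift uniquely up to isometry, and isometries lift. This proves the lemma
for the even $L$-groups. A lagrangian is the image of the first summand under an
isometry from a hyperbolic form, so formations lift, as do boundaries. Two
lagrangians which agree modulo $I$ have a common lagrangian complement. Hence two
lifts of a formation have the same class, which proves the lemma for the odd
$L$-groups.
\end{proof}

\begin{cor}\label{stalk}
Let $S$ be strictly henselian local of residue characteristic 2, and let $A$ be a
connective $S$-algebra with involution such that $\pi_0A$ is finite over $S$. Then
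$L(A)=0$.
\end{cor}

\begin{proof}
By Lemma \ref{hensel} and Proposition \ref{known}(ii) we may suppose that $A$ is
semisimple over a separably closed field of characteristic 2. A pair of simple
factors interchanged by the involution contributes nothing. Any other factor is a
matrix algebra over a purely inseparable extension $k$, on which the involution is
trivial. Every nonsingular quadratic form over $k$ is hyperbolic, and the odd
projective $L$-groups of a field vanish.
\end{proof}

\subsection{The construction of $\theta$}

\begin{defn}
Let $\cR$ be the $\infty$-category of pairs $(X,\cC)$, where $X$ is a quasicompact
quasiseparated scheme and $\cC$ is a $\Perf(X)$-linear category with duality such
that
$$L(\cC\otimes_X\Perf(\cO^{sh}_{X,x}))~=~0$$
at every geometric point $x$ of characteristic 2. A morphism
$(X,\cC)\to(X',\cC')$ is a map $X'\to X$ together with a $\Perf(X)$-linear duality
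preserving functor $\cC\to\cC'$. We bound all cardinalities by a fixed large
cardinal. The \'etale topology on $\cR^{op}$ is generated by the families
$(X,\cC)\to(U_i,\cC_{U_i})$ for \'etale covers $\{U_i\}$ of $X$.\hfill$\qed$
\end{defn}

By Corollary \ref{stalk}, $\cR$ contains $(\Spec S,\Perf(A))$ for every connective
$S$-algebra with involution such that $\pi_0A$ is finite over $S$. It also contains
every pair which is Zariski locally of this form.

\begin{prop}\label{null}
$T$ is an \'etale hypersheaf on $\cR^{op}$, and the space of natural
transformations $L\to T$ on $\cR$ is contractible.
\end{prop}

\begin{proof}
For the first statement it suffices to treat $T/2$ on the small \'etale site of a
single $X$. By Proposition \ref{known}(iii), $TC/2$ is a hypersheaf supported on the
closed subscheme $2=0$. So is its limit $(TC/2)^{hC_2}$. Affine schemes of
characteristic 2 have \'etale cohomological 2-dimension at most 1. Hence, for
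hypersheaves supported on $2=0$ with 2-power torsion homotopy sheaves, sections over
affine schemes commute with all colimits. By finite Zariski gluing the same is true
over quasicompact quasiseparated schemes. So $(TC/2)_{hC_2}$ is a hypersheaf, and
therefore so is $T/2$.

The hypersheaf $T$ vanishes where 2 is invertible. Since $L$ commutes with filtered
colimits, its stalks at all other geometric points vanish, by the definition of
$\cR$. So the hypersheafification of $L$ is extended by zero from the locus where 2
is invertible, and its mapping spectrum to $T$ is zero.
\end{proof}

The composite $L\to K^t\to T$ thus has a unique natural null-homotopy. It defines a
natural map
$$\psi~:~\Phi\to T$$
under $K^t$. For a connective algebra $A$ we have $T(A)=TC(A)^t$, and the
null-homotopy defines the lift $\theta:L(A)\to\Kinf(A)^t$. The fibre of $\psi$ is
the cofibre of $\theta$. Put
$$E(\cC)~=~\text{fibre}\,(\psi)/2.$$
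Theorem A is the statement that $E(A)=0$.

\begin{lem}\label{E}\
\begin{itemize}
\item[\rm(i)] A morphism of $\cR$ which is an equivalence of categories induces an
equivalence on $E$. In particular $E(A)$ does not depend on the choice of $S$.
\item[\rm(ii)] For fixed $X$, the functor $E$ takes Karoubi sequences to fibre
sequences, and $U\mapsto E(\cC_U)$ is a Nisnevich sheaf.
\item[\rm(iii)] For $A$ and $I$ as in Proposition {\rm\ref{known}(ii)}, with
$\pi_0A$ finite over $S$, we have $E(A)\simeq E(\pi_0A/I)$.
\item[\rm(iv)] If $(S,I)$ is henselian and $A$ is a commutative finite $S$-algebra,
then $E(A)\simeq E(A/IA)$.
\item[\rm(v)] Let $S$ be noetherian, $f\in S$, and let $A$ be a commutative finite
$S$-algebra. Put $A^h=A\otimes_SS^h$, where $S^h$ is the henselization along $f$. If
$E$ vanishes on $A[1/f]$, $A^h[1/f]$ and $A/fA$, then $E(A)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii) hold for $\Phi$ and $T$ separately, by Proposition
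\ref{known}(i) and the localization and excision theorems of \cite{TT}. Parts (iii)
and (iv) hold for $L$ and $\Kinf/2$ separately, by Proposition \ref{known}(ii),(iv)
and Lemma \ref{hensel}.

For (v), the categories of perfect complexes over $A$ and over $A^h$ supported on
$f=0$ are equivalent \cite{TT}. So $E(A)\to E(A^h)$ and $E(A[1/f])\to E(A^h[1/f])$
have the same fibre. Thus $E(A)\simeq E(A^h)\simeq E(A/fA)$, using (iv).
\end{proof}

\section{The proof of Theorem A for commutative rings}

\subsection{Fields of characteristic 2}

Let $k$ be a field of characteristic 2 with $[k:k^2]=2^r<\infty$. Let $k^s$ be a
separable closure and $\Gamma$ its Galois group, which has cohomological
2-dimension at most 1. With $C^{-1}$ the inverse Cartier operator, define groups
$\nu_j(k)$ and $H^{j+1}(k)$ by the exact sequence
$$0\to\nu_j(k)\to\Omega^j_k\xrightarrow{1-C^{-1}}\Omega^j_k/d\Omega^{j-1}_k
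\to H^{j+1}(k)\to0.$$
They vanish for $j>r$, and
$$\nu_j(k)=\nu_j(k^s)^\Gamma,\qquad H^{j+1}(k)=H^1(\Gamma;\nu_j(k^s)).$$

Let $W(k)$ be the Witt ring of symmetric forms and $I=I(k)$ its fundamental ideal,
so that $I^{r+1}=0$. Let $Wq(k)$ be the Witt group of quadratic forms. Then
$L_n(k)$ is $Wq(k)$ for even $n$ and is zero for odd $n$. Write $[1,b]$ for the form
$x^2+xy+by^2$. Kato \cite{Ka} proved that there are isomorphisms
\begin{align}
I^j/I^{j+1}&\cong\nu_j(k),&
\langle\!\langle a_1,\dots,a_j\rangle\!\rangle&\mapsto
\dlog a_1\cdots\dlog a_j,\label{kato1}\\
I^jWq/I^{j+1}Wq&\cong H^{j+1}(k),&
\langle\!\langle a_1,\dots,a_j\rangle\!\rangle[1,b]&\mapsto
b\dlog a_1\cdots\dlog a_j.\label{kato2}
\end{align}
By Geisser and Levine \cite{GL}, $K_j(k)$ has no 2-torsion, $K_j(k)/2=\nu_j(k)$,
and the map from Milnor $K$-theory to $K_j(k)$ has uniquely 2-divisible kernel and
cokernel.

\begin{prop}\label{field}
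$E(k)=0$ for the trivial involution on $k$.
\end{prop}

\begin{proof}
The uniqueness in Proposition \ref{null} holds equally for presheaves of
$L^s(k)$-modules on the \'etale site of $k$, so $\theta$ is $L^s(k)$-linear. The
graded ring $L^s_*(\F_2)$ has a unit in degree 2. We use it to identify all even
degrees, and all odd degrees.

\emph{Step 1: the groups $\pi_*K(k)^t$.} Duality acts on a symbol of length $j$ by
$(-1)^j$. So the $E^2$-term $\widehat H^{-i}(C_2;K_j(k))$ of the Tate spectral
sequence is $\nu_j(k)$ for $i+j$ even, and is zero for $i+j$ odd. The spectrum
$\tau_{>r}K(k)$ is bounded below and 2 acts invertibly on it, so its Tate
construction vanishes. Hence $\pi_1K(k)^t=0$, and $\pi_0K(k)^t$ has a finite
multiplicative filtration with quotients $\nu_j(k)$.

Consider the ring homomorphism $\Xi:W(k)\to\pi_0K(k)^t$. On the first quotient it
is the rank. It takes $\langle a\rangle-\langle1\rangle$ to a class of filtration 1
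whose leading term is the discriminant $a\in K_1(k)/2$. By multiplicativity it
induces the maps (\ref{kato1}) on the quotients, so it is an isomorphism. All of
this applies to every separable algebraic extension of $k$.

\emph{Step 2: the groups $\pi_*\Kinf(k)^t$.} By Proposition
\ref{known}(iii),(iv), $TC/2$ is the hypersheafification of $K/2$ on the \'etale
site of $k$. Both are uniformly bounded above there, so $K^t\to T$ is an
equivalence on stalks modulo 2. Since $K^t$ has homotopy groups of bounded exponent,
$T$ is its hypersheafification. Therefore
$$\pi_0T(k)=W(k^s)^\Gamma,\qquad\pi_1T(k)=H^1(\Gamma;W(k^s)).$$
By (\ref{kato1}) and downward induction on $j$ we have $I^j(k)=I^j(k^s)^\Gamma$, and
the sequences
$$0\to H^1(\Gamma;I^{j+1}(k^s))\to H^1(\Gamma;I^j(k^s))\to H^{j+1}(k)\to0$$
are exact. It follows that $\pi_1\Kinf(k)^t=0$, and that $\theta$ is given in degree
0 by a $W(k)$-linear map
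$$\theta_0~:~Wq(k)\to H^1(\Gamma;W(k^s)).$$

\emph{Step 3: the Arf invariant.} We claim that the composite of $\theta_0$ with
the rank $H^1(\Gamma;W(k^s))\to H^1(\Gamma;\Z/2)$ takes $[1,b]$ to the
Artin--Schreier class of $b$. Let $\rho$ be the composite
$$K^t\to\Z^t\to\Sigma\Z_{hC_2}\to\Sigma^2\Z/2$$
of the rank, the boundary map and the generator of $H^1(BC_2;\Z/2)$. On $\pi_2$ it
is the rank modulo 2. Let $G$ be the presheaf fibre of $\rho\Xi:L\to\Sigma^2\Z/2$.
By Proposition \ref{known}(i) there is a map $GW\to G$ extending
$K_{hC_2}\to\Z_{hC_2}\to\Sigma\Z/2$. As $L$ has zero stalk, the hypersheafification
of $G$ is the constant sheaf $\Sigma\Z/2$. By the construction of $\theta$, the
composite in the claim takes a form to its image under the resulting map
$$GW_0(k)\to\pi_0R\Gamma(\Gamma;\Sigma\Z/2)~=~H^1(\Gamma;\Z/2).$$

Over $k^s$ a nonsingular binary form is isometric to the hyperbolic plane $H$.
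Consider the homomorphism $O(H)\to GW_1(k^s)\to\Z/2$. It vanishes on the diagonal
matrices, which come from $K_1(k^s)$. It is nonzero on the interchange of the two
isotropic lines, which comes from the generator of $\pi_1BC_2$ under the map
$BC_2\to\Omega^\infty K_{hC_2}$ given by the self-dual object $k^s$. So the image of
a binary form classifies the $\Gamma$-set of its two isotropic lines. For $[1,b]$
this is the set of roots of $z^2+z=b$, as claimed.

\emph{Step 4.} By linearity $\theta_0$ maps $I^jWq(k)$ into
$H^1(\Gamma;I^j(k^s))$. By Step 3 it induces the maps (\ref{kato2}) on the
quotients. Both filtrations are finite, so $\theta_0$ is an isomorphism.
\end{proof}

\subsection{Rings with trivial involution}

\begin{prop}\label{trivial}
If $S$ is admissible, with trivial involution, then $E(S)=0$ for both signs
$\epsilon$.
\end{prop}

\begin{proof}
Apply Lemma \ref{E}(v) with $f=2$. By Proposition \ref{known}(iii),(v), $E$
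vanishes on $S[1/2]$ and $S^h[1/2]$. So we may assume that $2=0$ in $S$. Let $2^r$
bound the degrees $[k:k^2]$ of the residue fields. The same bound holds for all
ind-\'etale $S$-algebras.

We first show that $\Kinf/2$ has no homotopy in degrees $>r$ on these algebras.
This is true for the residue fields, by the proof of Proposition \ref{field}. So it
is true for henselian local rings, by Proposition \ref{known}(iv). Replacing
connective by nonconnective $K$-theory changes $\Kinf/2$ only in degrees $\leq0$,
and gives a Nisnevich sheaf commuting with filtered colimits. Nisnevich sheaves on a
noetherian scheme of finite dimension are hypercomplete \cite{CM}. So the bound on
the stalks gives the same bound on all sections, and on their filtered colimits.

It follows that $(\Kinf/2)^t$, and hence $E$, commutes with filtered colimits of
\'etale $S$-algebras. The stalks of the Nisnevich sheaf $E$ are therefore its values
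on henselian local rings. These vanish by Lemma \ref{E}(iv) and Proposition
\ref{field}. By hypercompleteness $E(S)=0$.
\end{proof}

\subsection{Rings with any involution}

\begin{prop}\label{comm}
If $A$ is a commutative finite algebra over an admissible ring $S$, then $E(A)=0$
for both signs $\epsilon$.
\end{prop}

\begin{proof}
We may take $S$ to be the fixed subring of $A$.

Suppose first that $a-\bar a$ is a unit for some $a\in A$. Then $A=S\oplus Sa$ is a
quadratic \'etale $S$-algebra. Let $Y$ be the Weil restriction of $\PP^1_A$ to $S$.
It has a double cover $\pi:\PP^1_A\times_A\PP^1_A\to Y$, whose deck transformation
$\sigma$ interchanges the factors. The line bundle $\cO(1,1)$ descends to a line
bundle $\cL$ on $Y$. Give $\Perf(Y)$ the duality $\mathcal Hom(-,\cL)$, with sign
$\epsilon$. Then $E(Y)=0$, by Proposition \ref{trivial} and Zariski descent.

Put $\cV=\pi_*\cO(1,0)$. The trace of the product $v\cdot\sigma(w)$ is a
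nonsingular symmetric form $\cV\times\cV\to\cL$, whose adjoint involution on
$A\subseteq\End(\cV)$ is the given one. So $P\mapsto\cV\otimes_AP$ is a duality
preserving functor $\Perf(A)\to\Perf(Y)$. The exceptional collection
$\cO,\cO(1,0),\cO(0,1),\cO(1,1)$ on $\PP^1\times\PP^1$ shows, by faithfully flat
descent, that this functor is fully faithful, and that there is a semiorthogonal
decomposition
$$\Perf(Y)~=~\langle\,\Perf(S)\otimes\cO,~\Perf(A),~\Perf(S)\otimes\cL\,\rangle$$
(compare Swan \cite{Sw}). The duality interchanges the outer terms, so the quotient
by $\Perf(A)$ is metabolic. Thus the morphism
$(\Spec S,\Perf(A))\to(Y,\Perf(Y))$ of $\cR$ induces equivalences on $\Phi$ and $T$,
and $E(A)\simeq E(Y)=0$.

In general, choose finitely many generators of the $S$-algebra $A$, and use
induction on the number which are not fixed by the involution. If there are none,
Proposition \ref{trivial} applies. Otherwise let $a$ be one of them, and put
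$f=(a-\bar a)^2\in S$. The first case applies to $A[1/f]$ and $A^h[1/f]$. By Lemma
\ref{E}(iii) and induction, $E(A/fA)\simeq E(A/(a-\bar a))=0$. So $E(A)=0$ by Lemma
\ref{E}(v).
\end{proof}

\section{Finite algebras and the proof of Theorem A}

In this section $S$ is admissible, and ideals are two-sided and invariant under the
involution. The first two subsections use nilinvariance in the manner of Land and
Tamme \cite{LT}.

\subsection{Generic Morita equivalence}

\begin{defn}
Two algebras with involution are \emph{Morita equivalent} if they are the corners
$e\Lambda e$ and $(1-e)\Lambda(1-e)$ of an algebra with involution $\Lambda$, where
$e=\bar e$ is an idempotent and each of $e$ and $1-e$ generates $\Lambda$ as an
ideal. For $f\in S$, a finite $S$-algebra $A$ is \emph{$f$-acyclic} if $E(A/J)=0$
for every ideal $J$ containing a power of $f$.\hfill$\qed$
\end{defn}

\begin{lem}\label{morita}
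Let $A$ and $B$ be $f$-acyclic finite $S$-algebras such that $A[1/f]$ and $B[1/f]$
are Morita equivalent over $S[1/f]$. Then $E(A)\simeq E(B)$.
\end{lem}

\begin{proof}
First let $\Lambda$ be any finite $S$-algebra and $e=\bar e$ an idempotent. The
quotient of $\Perf(\Lambda)$ by $\Perf(e\Lambda e)$ is the category of perfect
modules over the cofibre of $\Lambda e\otimes^L_{e\Lambda e}e\Lambda\to\Lambda$.
This is a connective $S$-algebra with involution, with
$\pi_0=\Lambda/\Lambda e\Lambda$. So Lemma \ref{E}(ii),(iii) gives a fibre sequence
\begin{equation}\label{corner}
E(e\Lambda e)\to E(\Lambda)\to E(\Lambda/\Lambda e\Lambda).
\end{equation}

Now choose a finitely generated $A$-$B$ sub-bimodule $N$ of the off-diagonal part
of the given Morita equivalence, generating it over $S[1/f]$. Multiplication gives
pairings
$$N\otimes_B\bar N\to A[1/f],\qquad\bar N\otimes_AN\to B[1/f].$$
After multiplication by a power of $f$ they lift to bimodule maps into $A$ and $B$,
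since $S$ is noetherian. After multiplication by a further power, the lifts are
compatible with the involutions and satisfy the associativity identities, since
these conditions are linear in the pairings. We obtain a finite $S$-algebra
$$\Lambda~=~\begin{pmatrix}A&N\\ \bar N&B\end{pmatrix}.$$
Its quotients by the two diagonal idempotents are quotients of $B$ and of $A$ by
ideals containing a power of $f$. So (\ref{corner}) gives
$E(A)\simeq E(\Lambda)\simeq E(B)$.
\end{proof}

\subsection{Split algebras}

Call a finite $S$-algebra $A$ \emph{split} if, for each residue field $k$ of $S$,
every simple quotient ring of $A\otimes_Sk$ is a matrix ring over a field. Quotients
of split algebras are split.

We shall argue twice by noetherian induction. If $E(A)\neq0$, we can replace $A$ by
a quotient so that $E(A)\neq0$ and $E$ vanishes on all proper quotients of $A$. Call
such an algebra \emph{minimal}. By Lemma \ref{E}(iii) it has no nonzero nilpotent
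ideal. We may suppose $S\subseteq A$, and then $S$ is reduced. If $\mathfrak p$ is a
minimal prime of $S$, then $F=S_{\mathfrak p}$ is a field and $A_F=A\otimes_SF$ is
semisimple. Moreover $A$ is $f$-acyclic for every $f\notin\mathfrak p$.

\begin{prop}\label{split}
If $A$ is split then $E(A)=0$.
\end{prop}

\begin{proof}
Otherwise we may assume that $A$ is minimal. By the Skolem--Noether theorem, $A_F$
is a product of algebras $\End_{Z_i}(V_i)$. Here $Z_i$ is a field with involution,
or a product of two fields interchanged by the involution, and the involution on
$\End_{Z_i}(V_i)$ is adjoint to a nonsingular $\epsilon_i$-hermitian form.

Choose finite $S$-subalgebras $O_i\subseteq Z_i$ which span $Z_i$ over $F$. Let
$H_i$ be the $\epsilon_i$-hermitian hyperbolic plane over $O_i$, and put
$B=\prod_i\End_{O_i}(H_i)$. As a category with duality, $\Perf(B)$ is the product of
the $\Perf(O_i)$ with signs $\epsilon_i$. The quotients of $B$ have the same form, so
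$E$ vanishes on $B$ and on all its quotients by Proposition \ref{comm}.

The algebra $\prod_i\End_{Z_i}(V_i\perp(H_i\otimes F))$ is a Morita equivalence
between $A_F$ and $B_F$. It is defined over $S[1/f]$ for some
$f\notin\mathfrak p$. Lemma \ref{morita} gives $E(A)\simeq E(B)=0$, a contradiction.
\end{proof}

\subsection{A splitting scheme}

The next lemma extends a Severi--Brauer variety over all of $S$. The extension need
not be flat, but it retains a substitute for the direct image functor.

\begin{lem}\label{scheme}
Let $A$ be minimal, and let $S$ be the fixed subring of its centre. There are a
finite $S$-algebra $A'$ and a projective $S$-scheme $p:W\to\Spec S$ such that:
\begin{itemize}
\item[\rm(i)] $E(A')\simeq E(A)$;
\item[\rm(ii)] for every $x\in W$ the simple quotients of $A'\otimes_Sk(x)$ are
matrix rings over fields;
\item[\rm(iii)] there is an $S$-linear exact functor $\varphi:\Perf(W)\to\Perf(S)$
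with $\varphi p^*\simeq{\rm id}$.
\end{itemize}
\end{lem}

\begin{proof}
The centre $Z$ of $A_F$ is reduced and has fixed field $F$. So $Z$ is $F$ or a
quadratic \'etale $F$-algebra, and $A_F$ is an Azumaya algebra over $Z$. Let $X$ be
the Weil restriction to $F$ of its Severi--Brauer variety. Geometrically $X$ is a
product of one or two projective spaces, so $R\Gamma(X,\cO)=F$. Also
$A_F\otimes\cO_X$ is the endomorphism algebra of a vector bundle over
$Z\otimes\cO_X$.

Embed $X$ in $\PP^n_F$, and take a finite resolution of $\cO_X$ by sums of line
bundles $\cO(i)$. Rescaling the differentials by elements of $S\setminus\mathfrak p$,
we obtain a perfect complex $\cF_0$ on $\PP=\PP^n_S$ whose restriction to $\PP^n_F$
is $\cO_X$. Put $V=R\Gamma(\PP,\cF_0)$, a perfect complex over $S$. By spreading out
from $F$, choose $f\notin\mathfrak p$ such that $V[1/f]\simeq S[1/f]$, and such that
$A\otimes_Sk(x)$ is a product of matrix rings over fields at every point $x$ of the
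support of $\cF_0$ where $f\neq0$.

Choose a map $V\to S$ which is an equivalence after inverting $f$, and let $Q$ be
its fibre. Let $\cF$ be the cofibre of the composite
$$\cO_\PP\otimes_SQ\to\cO_\PP\otimes_SV\to\cF_0.$$
Then $\cF$ is perfect, agrees with $\cF_0$ where $f\neq0$, and has
$R\Gamma(\PP,\cF)\simeq S$. A bounded coherent complex is the direct image of a
bounded coherent complex on some closed subscheme with the same support
\cite[Lemma 7.40]{Ro}. So write $\cF=\iota_*\cG$ with $\iota:W\to\PP$, and put
$$\varphi(P)~=~R\Gamma(W,\cG\otimes P).$$
The $\cO_W(i)$ generate $\Perf(W)$, and $\varphi(\cO_W(i))=R\Gamma(\PP,\cF(i))$ is
perfect over $S$. So $\varphi$ takes values in $\Perf(S)$. Since
$\varphi(\cO_W)\simeq S$, this proves (iii).

Put $A'=S+fA$, so that $A'[1/f]=A[1/f]$. The ideal $fA$ becomes nilpotent in any
quotient of $A'$ killed by a power of $f$, and $A'/fA$ is a quotient of $S$. This
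proves (ii) at the points where $f=0$; at the other points it holds by the choice of
$f$. It also shows that $A'$ is $f$-acyclic, by Lemma \ref{E}(iii) and Proposition
\ref{trivial}. So (i) follows from Lemma \ref{morita}.
\end{proof}

\subsection{Descent along the square of $W$}

The functor $\varphi$ does not preserve dualities. We correct this by a
multiplicative version of the hyperbolic construction, an idea which appears in a
different setting in Bartels and L\"uck \cite{BL}.

For an $S$-linear category $\cC$, let $N(\cC)=\cC\otimes_S\cC^{op}$, with the duality
interchanging the factors. Any $S$-linear exact functor induces a duality preserving
functor on $N$, and $N(\Perf(S))=\Perf(S)$. Put $\cN=N(\Perf(W))$. By Lemma
\ref{scheme}(iii) there are duality preserving $S$-linear functors
$$\eta=N(p^*):\Perf(S)\to\cN,\qquad\tau=N(\varphi):\cN\to\Perf(S),\qquad
\tau\eta\simeq{\rm id}.$$

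\begin{proof}[Proof of Theorem A]
If the theorem is false there is a minimal algebra $A$. Take $S$, $A'$ and
$W\subseteq\PP$ as in Lemma \ref{scheme} and its proof, and put $\cC=\Perf(A')$.
Tensor products in this proof are over $S$.

Dualization identifies $\Perf(W)^{op}$ with $\Perf(W)$. So $\cN$ is the category of
perfect complexes on the derived product $W\times^L_SW$, with the usual duality
composed with the interchange of the factors. It is therefore linear, as a category
with duality, over the quotient scheme $Y=(\PP\times_S\PP)/C_2$, which is of finite
type over $S$.

Let $U\subseteq Y$ be an affine open subset, and let $B$ be the ring of functions on
its inverse image in the ordinary product $W\times_SW$. Over $U$, the category
$\cC\otimes\cN$ consists of the perfect modules over a connective algebra with
involution whose $\pi_0$ is $A'\otimes B$. This is a finite $\cO(U)$-algebra, and it
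is split by Lemma \ref{scheme}(ii). Thus $(Y,\cC\otimes\cN)$ is in $\cR$, and
$$E(\cC\otimes\cN)~=~0$$
by Proposition \ref{split} and Lemma \ref{E}(ii),(iii). The same argument over
$Y\times_SY$ gives $E(\cC\otimes\cN\otimes\cN)=0$.

Let $\eta_1,\eta_2:\cN\to\cN\otimes\cN$ insert $\eta$ in the first and second
factor. They lie over the two projections $Y\times_SY\to Y$, so we have a diagram in
$\cR$
\begin{equation}\label{eq}
\cC\xrightarrow{~\eta~}\cC\otimes\cN\rightrightarrows\cC\otimes\cN\otimes\cN.
\end{equation}
Let $h$ be either of the functors $\pi_n(\Phi/2)$ and $\pi_n(T/2)$. Both are defined
on all categories with duality, so $\tau$ acts on them. We claim that $h$ takes
(\ref{eq}) to an equalizer. The map $\eta$ is injective because $\tau\eta=1$. If
$z\in h(\cC\otimes\cN)$ satisfies $\eta_1z=\eta_2z$, then applying $\tau$ to the
first factor $\cN$ gives $z=\eta\tau z$. This proves the claim.

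The transformation $\psi$ is natural for the maps in (\ref{eq}), and is an
equivalence modulo 2 on the second and third terms. So it induces an isomorphism on
the equalizers. Hence $E(A)\simeq E(A')=0$, a contradiction.

Thus $\theta$ is an equivalence modulo 2. Since $K(A)^t$ and $TC(A)^t$ are
2-complete, Theorem A follows.
\end{proof}

By Proposition \ref{known}(i), $\Phi(A)$ is also the cofibre of
$GW(A)\to K(A)^{hC_2}$. So Theorem A identifies the 2-adic error term in the homotopy
limit problem for the quadratic Poincar\'e structure with $TC(A)^t$.

\section{The calculation of $\UNil_*(A)$}

\subsection{The proof of Theorem B}

Let $K^h(A)$ be the $K$-theory of finite complexes of free modules. It has the same
higher homotopy groups as $K(A)$, and its $\pi_0$ is the subgroup generated by
$[A]$. The Rothenberg sequence says that the square
$$\begin{CD}
L^h(A)@>>>L^p(A)\\
@V\Xi VV@VV\Xi V\\
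K^h(A)^t@>>>K(A)^t
\end{CD}$$
is cartesian \cite{WW,CDH4}. So Theorem A also gives a natural fibre sequence
$$L^h(A)^\wedge_2\to K^h(A)^t\to TC(A)^t.$$

Apply this to $A[x]$, which is finite over $S[x]$, and to $A$, and take the fibres
of the augmentation. The fibre of $K^h(A[x])\to K^h(A)$ is $\tau_{\geq1}NK(A)$. The
fibre of $L^h(A[x])\to L^h(A)$ has homotopy groups $\UNil_*(A)$, by (\ref{cr}). These
have exponent dividing 4 by Farrell \cite{Fa}, so this fibre is already 2-complete.
The resulting long exact sequence is that of Theorem B. If $A$ is regular then
$NK(A)=0$, by Quillen's homotopy invariance theorem.\hfill$\qed$

\subsection{Smooth algebras in characteristic 2}

Let $R$ be smooth of dimension $d$ over a perfect field of characteristic 2, with
trivial involution. Put $\Omega^j_+=\ker(\Omega^j_{R[x]}\to\Omega^j_R)$, the forms of
positive weight when $x$ and $dx$ have weight 1.

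\begin{cor}
$\UNil_n(R)=0$ for odd $n$. For even $n$, the group $\UNil_n(R)$ has a finite
filtration with quotients
$$\coker(1-C^{-1}:\Omega^j_+\to\Omega^j_+/d\Omega^{j-1}_+)\qquad(0\leq j\leq d+1).$$
\end{cor}

\begin{proof}
By Proposition \ref{known}(iii),(iv), $TC/2$ is the \'etale hypersheafification of
$K/2$ on smooth algebras. By \cite{GL}, the \'etale sheaf $\mathcal K_j$ has no
2-torsion, and $\mathcal K_j/2=\nu_j$. At each stalk, $\nu_j$ injects into $\nu_j$ of
the fraction field. So, as in \S2.1, duality acts on $\mathcal K_j$ by $(-1)^j$
modulo a uniquely 2-divisible subsheaf.

The Postnikov filtration of $K$ therefore gives a natural finite filtration of $T$,
whose $j$-th quotient has homotopy sheaf $\nu_j$ in every even degree and zero in
every odd degree. On an affine scheme this quotient has homotopy groups $H^0(\nu_j)$
in even degrees and $H^1(\nu_j)$ in odd degrees. These are the kernel and cokernel of
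$1-C^{-1}:\Omega^j\to\Omega^j/d\Omega^{j-1}$.

The operator $C^{-1}$ is injective and doubles weights. Looking at the component of
highest weight shows that $1-C^{-1}$ is injective on $\Omega^j_+$. So $NTC(R)^t$ has
homotopy only in odd degrees, filtered by the stated cokernels. Now apply Theorem B.
\end{proof}

For $R=\F_2$ the cokernel with $j=1$ vanishes. We recover the description in
\cite{CR} of $\UNil_{2k}(\F_2)$ as the cokernel of $a\mapsto a^2-a$ on
$\F_2[x]/\F_2$.

\end{document}
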